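\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mss}{\mathcal{M}^{\mathrm{ss}}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\inv}[1]{[#1]_{\mathrm{inv}}}
\newcommand{\sumbar}{\mathop{\overline{\sum}}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Res}{Res}
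\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\spn}{span}

\title{Counting principal bundles on families of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct Joyce-type enumerative invariants of semistable principal $G$-bundles on curves and give a closed formula for them, for every connected reductive group $G$, in every degree and genus. The formula is the residue of a regularized sum of integrals over Picard varieties. It holds in the Chow ring of the base of any smooth family of curves, and it applies to all classes on the moduli stack, tautological or not.

For $G=\mathrm{GL}_r$ and the cohomology of a single curve, this is Bu's formula for Joyce's invariants. We also relate the invariants to the Verlinde numbers in non-coprime rank and degree, and evaluate them on elliptic curves for all semisimple groups.
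\end{abstract}

\tableofcontents

\section{Introduction}

Let $\pi\colon X\to S$ be a smooth family of complex projective curves, and let $G$ be a connected reductive group. Write $\M$ for the stack of $G$-bundles of degree $\delta\in\pi_1(G)$ on the fibres, rigidified by the connected centre of $G$, and $\Mss$ for its semistable locus. This paper is about integration over $\Mss$.

Suppose first that $S$ is a point. For vector bundles of coprime rank and degree, $\Mss$ is a smooth projective variety. Its cohomology is generated by the classes of Atiyah--Bott \cite{AB}, whose integrals were predicted by Witten \cite{Wi} and computed by Jeffrey--Kirwan \cite{JK}. Versions of Witten's formulae for other groups were proved by Meinrenken \cite{Me} and Teleman--Woodward \cite{TW2}, and Szenes \cite{Sz} turned Witten's series into residues.

In general, $\Mss$ has infinite stabilizers, and the integral itself has to be defined. For vector bundles there are several ways to do this \cite{JKKW,Jo,FT}; see Bu--Kiem \cite{BK} for a comparison. Joyce's class $\inv{\Mss}$ \cite{Jo} is the one that appears in wall-crossing formulae. It has been recovered from parabolic bundles by Moreira \cite{Mo}, and related to $K$-theory by Karpov--Moreira \cite{KM}. Bu \cite[Theorems~5.4 and~5.7]{Bu} computed it in every rank and degree, as a regularized sum of iterated Lie brackets of the classes of Picard varieties. For other groups, invariants of this kind are anticipated in \cite{BuV}, by analogy with the motivic theory of \cite{BIK}.

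We define invariants $\inv{\Mss}$ for every $G$ and every family by a wall-crossing relation of Joyce's type (Theorem~\ref{thm:inv}). Our main result, Theorem~\ref{thm:main}, is the identity
\begin{equation}\label{eq:intro}
\int_{\inv{\Mss}}e^\Theta\gamma
=\Res\sumbar_{\substack{d\in\delta\\ \omega_i(d)\le0\text{ for all }i}}
c(d)\int_{\Pic_T^d}\frac{\iota_d^*(e^\Theta\gamma)}{e(N_d)}
\end{equation}
in the rational Chow ring of $S$. Here $\gamma$ is any class on $\M$, and $\Theta$ is any non-zero multiple of the determinant class. The sum runs over the degrees $d$ of bundles for a maximal torus $T$, the $\omega_i$ are the fundamental weights, and $e(N_d)$ is the explicit Euler class \eqref{eq:euler}. The operator $\Res$ is a Jeffrey--Kirwan residue averaged over the Weyl group. The rational numbers $c(d)$ are given by a finite recursion. If $m$ of the inequalities are equalities, then for the standard choice of invariants,
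\[
c(d)=\frac1{m+1}\quad\text{for }\mathrm{GL}_r,
\qquad
c(d)=\frac1{4^m}\binom{2m}{m}\quad\text{for }\mathrm{Sp}_{2\ell}\text{ and }\mathrm{SO}_{2\ell+1}.
\]

Formula \eqref{eq:intro} extends Bu's formula for $\inv{\Mss}$ in three directions: the group is arbitrary, the curve may vary, and the identity holds for algebraic cycles modulo rational equivalence. The last two extensions appear to be new already for vector bundles of coprime rank and degree. We also prove a Riemann--Roch theorem for the invariants of $\mathrm{GL}_r$ (Theorem~\ref{thm:RR}), which answers the question on the Verlinde formula in \cite[\S1]{Bu}. For a semisimple group with exponents $m_1,\dots,m_\ell$ and an elliptic curve, we find
\[
\int_{\inv{\Mss}}1=\pm\frac{m_1\cdots m_\ell}{|W|\,|\pi_1(G)|}.
\]

Bu's proof uses stable pairs. Ours uses parabolic bundles, and follows the idea of playing wall-crossing against affine Weyl symmetry, which is due to Teleman--Woodward \cite{TW2}, Szenes--Trapeznikova \cite{ST} and Moreira \cite{Mo}. To reach arbitrary cycles, we let affine reflections act on the whole Chow ring through divided differences, in the manner of Kostant--Kumar \cite{KK}. Translations then act unipotently. This gives a meaning to the regularized sum in \eqref{eq:intro}, and it leads to a vanishing lemma that needs no generators for the Chow ring.

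We do not treat the pair invariants of \cite{Bu}. It also remains open whether \eqref{eq:intro} extends to families of nodal curves.

In \S\ref{sec:back} we set up the moduli stacks and their wall-crossing. The main results are stated in \S\ref{sec:main} and compared there with earlier work, and \S\ref{sec:ell} deals with elliptic curves. Appendix~\ref{app:res} contains the material on sums, residues and cones. The main results are proved in Appendix~\ref{app:proof}.

\section{Background material}\label{sec:back}

\subsection{Moduli stacks of principal bundles}

Let $S$ be a connected smooth quasi-projective complex variety, and $\pi\colon X\to S$ a smooth projective family of connected curves of genus $g\ge0$, with a section $x$. Assuming a section is harmless, since pull-back along $X\to S$ is injective on rational Chow groups. Put $K=c_1(\omega_{X/S})$ and $\psi=x^*K$.

For a smooth stack $\cY$, let $A^j(\cY)$ be the limit, over open substacks of finite type, of the rational Chow groups of codimension $j$ \cite{Kr}. Put $A^*=\bigoplus_jA^j$. If $\cY$ is Deligne--Mumford and proper over $S$, then $\int_\cY$ denotes push-forward to $A^*(S)$. All statements and proofs also hold with rational cohomology in place of $A^*$.

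Fix $T\subset B\subset G$, and let $Z$ be the connected centre. We write $\Phi\supset\Phi^+$ for the roots, $2\rho$ for the sum of the positive roots, $W$ for the Weyl group, and $\omega_1,\dots,\omega_\ell$ for the fundamental weights. Let $\Lambda=X_*(T)$ and $V=\Lambda_\R/X_*(Z)_\R$. We identify $V$ with the span of the coroots, and omit the projection $\Lambda\to V$ from the notation. A degree $\delta\in\pi_1(G)$ is a coset of the coroot lattice in $\Lambda$.

Fix a rational $W$-invariant inner product on $V$. The polar of a cone $\Gamma\subset V$ is $\Gamma^\circ=\{a\in V:(a,\Gamma)\le0\}$. All cones and chambers are closed. The dominant chamber $C_0$ has polar $\{\omega_1,\dots,\omega_\ell\le0\}$.

Levi subgroups $M$ will always contain $T$. Let $Z_M$ be the connected centre of $M$, and $W_M$ its Weyl group. Then $V=V_M\oplus U_M$, where $V_M$ is spanned by the coroots of $M$, and $U_M$ by the lattice $X_*(Z_M/Z)$. The non-zero restrictions of roots cut $U_M$ into chambers. As $M$ varies, these chambers are exactly the faces of Weyl chambers. We call $M$ \emph{maximal} if $\dim U_M=1$.

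Let $\M=\M_G^\delta$ be the stack of $G$-bundles of degree $\delta$ on the fibres of $\pi$, rigidified by $Z$. It is smooth over $S$, of relative dimension $(g-1)\dim G+\dim Z$. Its universal bundle is denoted by $E$. For $G=T$ it is the relative Picard scheme $\Pic_T^d$.

Given $\delta'\in\pi_1(M)$ over $\delta$, let $\widetilde\M_M^{\delta'}$ be the stack of $M$-bundles of degree $\delta'$, rigidified by $Z$ only. It maps to $\M$, and it is a $Z_M/Z$-gerbe over $\M_M^{\delta'}$. The classes $c_1(E_\chi|_x)$, for characters $\chi$ of $M/Z$, give an isomorphism
\begin{equation}\label{eq:gerbe}
A^*(\widetilde\M_M^{\delta'})=A^*(\M_M^{\delta'})\otimes\Q[U_M].
\end{equation}
Indeed, trivializing the lines $E_\chi|_x$ leaves a finite gerbe, and finite gerbes do not change rational Chow rings. Thus classes on $\M$ restrict to polynomial functions on $U_M$, and integrals over $\M_M^{\delta'}$ are taken coefficientwise.

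The normal complex of $\widetilde\M_M^{\delta'}\to\M$ is $N_M=R\pi_*(E\times^M\mathfrak g/\mathfrak m)[1]$. A summand of rank $k$ and central weight $\beta$ has Chern character $e^\beta\sum_j\ch_j$, with $\ch_j$ in $A^j(\M_M^{\delta'})$. Its Euler class is, as usual,
\[
\beta^k\exp\sum_{j\ge1}(-1)^{j-1}(j-1)!\,\ch_j\,\beta^{-j},
\]
and $e(N_M)$ is the product of these classes.

For $M=T$, we write $\iota_d\colon\widetilde\M_T^d\to\M$ for the map, $N_d$ for its normal complex, and $z$ for the variable in $U_T=V$. Then $c_1(E_\alpha)=\alpha(z)+y_\alpha$, where $y_\alpha\in A^1(X\times_S\Pic^d_T)$ vanishes along $x$. We have
\begin{equation}\label{eq:euler}
\frac1{e(N_d)}=(-1)^{2\rho(d)+(g-1)|\Phi^+|}\prod_{\alpha\in\Phi^+}\alpha(z)^{2-2g}
\exp\Bigl(-\pi_*\Bigl(K\log\Bigl(1+\frac{y_\alpha}{\alpha(z)}\Bigr)\Bigr)\Bigr).
\end{equation}
To see this, note that the dual of $R\pi_*E_{-\alpha}$ is $R\pi_*(E_\alpha\otimes\omega_{X/S})[1]$, and that dualizing multiplies an Euler class by $(-1)^{\mathrm{rank}}$. By Grothendieck--Riemann--Roch, the sum of this dual and $R\pi_*E_\alpha$ has Chern character $-\pi_*(Ke^{\alpha(z)+y_\alpha})$.

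\begin{definition}
A class $\Theta\in A^1(\M)$ is \emph{admissible} if there is a non-degenerate $W$-invariant rational symmetric form $b$ on $V$ such that $\iota_d^*\Theta-b(d,z)\in A^1(\Pic_T^d)$ for all $d\in\delta$.
\end{definition}

The determinant class $-c_1(R\pi_*\operatorname{ad}E)$ is admissible, with $b=-\sum_{\alpha\in\Phi}\alpha\otimes\alpha$, and so are its non-zero multiples. For every root $\alpha$, the linear form $b(\alpha^\vee,z)$ is a non-zero multiple of $\alpha(z)$.

\subsection{Moduli stacks of parabolic bundles}

Let $x=x_1,\dots,x_n$ be disjoint sections of $\pi$, with $n\ge1$. Let $\cP\to\M$ be the stack of bundles with a reduction to $B$, called a flag, at each $x_j$. A \emph{weight} is a tuple $a=(a_1,\dots,a_n)$ of rational points of the open alcove $\{0<\alpha<1\text{ for }\alpha\in\Phi^+\}\subset V$.

For $\eta\in\Lambda$, let $P_\eta$ be the parabolic subgroup with roots $\alpha(\eta)\ge0$. A reduction of a point of $\cP$ to $P_\eta$ has a degree $d\in\delta$, and the flags have relative positions $v_j\in W$. These are defined modulo the coroots and the Weyl group of the centralizer of $\eta$, respectively. The number $(\eta,d+\sum_jv_ja_j)$ is the \emph{parabolic degree} of the reduction. A point is \emph{$a$-semistable} if all its parabolic degrees are $\le0$.

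After conjugating $\eta$, we may and always will assume that $v_1=1$. For $d\in\delta$ and $v=(v_2,\dots,v_n)\in W^{n-1}$, put
\[
p(d,v;a)=d+a_1+\sum_{j\ge2}v_ja_j\in V.
\]
The conditions $p(d,v;a)\in V_L$, with $L$ a maximal Levi subgroup, define a locally finite set of \emph{walls}. A weight on no wall is \emph{generic}. Giving a $T$-bundle the flags $B,v_2B,\dots,v_nB$ defines a map $\iota_{d,v}\colon\widetilde\M_T^d\to\cP$. Its normal complex $N_{d,v}$ is the sum of $N_d$ and the lines $E_{-v_j\alpha}|_{x_j}$, for $\alpha\in\Phi^+$ and $1\le j\le n$.

\begin{proposition}\label{prop:gms}
The $a$-semistable points form an open substack $\cP(a)\subset\cP$ of finite type, with a good moduli space that is proper over $S$. Filtrations $[\mathbb A^1/\Gm]\to\cP(a)$ are the reductions of parabolic degree zero. A point that reduces, together with its flags, to a Levi subgroup $M$ lies in $\cP(a)$ if and only if it is semistable for $M$ and $p(d,v;a)\in V_M$. If $a$ is generic, then $\cP(a)$ is Deligne--Mumford and proper over $S$.
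\end{proposition}

\begin{proof}
This is standard for a single curve \cite{TW1,BS,He,AHH}. We recall why the good moduli space exists and is proper in families, which is an \'etale-local question on $S$.

Take $m$ with all $ma_j$ in the coroot lattice. Locally there is a cyclic cover $\widetilde X\to X$ of degree $m$, totally ramified along the $x_j$ and some auxiliary sections. By the correspondence of \cite{TW1,BS}, before rigidification $\cP(a)$ is finite \'etale over a union of components of the stack of $\mathbb Z/m$-equivariant semistable $G$-bundles on $\widetilde X$.

The stack of semistable $G$-bundles of given degree on $\widetilde X/S$ has a good moduli space proper over $S$, by \cite{HH}. The same then holds for its quotient by $\mathbb Z/m$. \'Etale-locally over its good moduli space, this quotient has the form $[Y/H]$, with $Y$ affine and $H=\mathrm{GL}_N$ \cite{AHR}. Equivariant bundles correspond to stacks $[Y^h/Z_H(h)]$, for finitely many $h\in H$ of finite order. Luna's theorem \cite{Lu} says that $Y^h/\!/Z_H(h)\to Y/\!/H$ is finite, and this gives properness.

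The description of filtrations and of Levi reductions is a fibrewise statement. It shows that for generic $a$, no stabilizer contains $\Gm$. Closed points have reductive stabilizers, so all stabilizers are finite.
\end{proof}

\subsection{Wall-crossing for parabolic bundles}

Let $L$ be a maximal Levi subgroup, and $\eta$ a generator of $X_*(Z_L/Z)$. Write $t$ for the coordinate on $U_L$ dual to $\eta$, and $\res_t$ for the coefficient of $t^{-1}$. Suppose that the weight $a^0$ lies on no wall associated with a maximal Levi subgroup other than $L$. Let $a^\pm$ be obtained by replacing $a_1^0$ with $a_1^0\mp\varepsilon\eta$, for small $\varepsilon>0$.

Consider pairs $(\delta',v)$, where $\delta'\in\pi_1(L)$ lies over $\delta$, each $v_j$ is of minimal length in $W_Lv_j$, and $p(d,v;a^0)\in V_L$ for $d\in\delta'$. There are finitely many such pairs. For each of them, the projections of the $v_ja^0_j$ to $V_L$ form a generic weight for $L$. Let $\cP_{L,\delta',v}$ be the corresponding proper stack of parabolic $L$-bundles. Let $N_{L,v}$ be the part of the tangent complex of $\cP$ on which $\eta$ has non-zero weights.

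\begin{proposition}\label{prop:wc}
For every $\gamma\in A^*(\cP(a^0))$,
\[
\int_{\cP(a^+)}\gamma-\int_{\cP(a^-)}\gamma
=\sum_{(\delta',v)}\res_t\int_{\cP_{L,\delta',v}}\frac{\gamma}{e(N_{L,v})}.
\]
\end{proposition}

\begin{proof}
We use the master space argument of Kalkman \cite{Ka} and Thaddeus \cite{Th}. Put $\cY=\cP(a^0)$. Choose a character $\chi$ of $L/Z$ with $k=\chi(\eta)>0$, and let $\cL$ be the line bundle that it defines using the flag at $x$.

By the definition of the parabolic degree, $\cP(a^\pm)$ consists of the points of $\cY$ all of whose filtrations have non-negative weight on $\cL^{\pm1}$. By Proposition~\ref{prop:gms}, a primitive one-parameter subgroup of a stabilizer in $\cY$ is given by $\pm\eta$ on a reduction to $L$. So it acts non-trivially on $\cL$. The graded points with cocharacter $\eta$ form a stack $\mathcal Z$, which is a $\Gm$-gerbe over $\coprod\cP_{L,\delta',v}$.

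Inside $\mathbb P(\cL\oplus\mathcal O)\to\cY$, let $\mathbb M$ be the union of three pieces: the $\Gm$-torsor $\cL^\times$, the copy of $\cP(a^+)$ in the zero section, and the copy of $\cP(a^-)$ in the section at infinity. By the Hilbert--Mumford criterion, $\mathbb M$ is the semistable locus of $\mathcal O(2)\otimes\cL$ relative to the good moduli space of $\cY$. Hence its good moduli space is proper over $S$. None of its stabilizers contains $\Gm$, so $\mathbb M$ is a smooth Deligne--Mumford stack, proper over $S$.

Let $\Gm$ scale the fibres of $\cL$, with equivariant parameter $u$. The fixed loci are $\cP(a^+)$, $\cP(a^-)$ and $\cL^\times|_{\mathcal Z}$. Their normal bundles have Euler classes $c_1(\cL)-u$, $u-c_1(\cL)$ and $e(N_{L,v})$. The last fixed locus is a $\mu_k$-gerbe over $\coprod\cP_{L,\delta',v}$, and on it $u=kt$. Now apply the localization theorem \cite[\S5.3]{Kr} to $\int_{\mathbb M}\gamma$, which is polynomial in $u$, and take the coefficient of $u^{-1}$. The factor $1/k$ from the gerbe cancels against $\res_u=k\res_t$.
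\end{proof}

\section{Counting principal bundles}\label{sec:main}

We use two operations that are defined in Appendix~\ref{app:res}. One is the regularized sum $\sumbar$. The other is the Jeffrey--Kirwan residue $J_{\xi,C}$ on $U_M$, attached to a chamber $C$ and a generic covector $\xi$.

\subsection{The invariants}

As in the motivic theory of \cite{BIK}, the invariants depend on a measure.

\begin{definition}
A \emph{stability measure} $\mu$ consists of a rational probability measure $\mu_M$ on the set of chambers of each $U_M$, compatibly with the action of $W$. The standard choice is the \emph{uniform} one. A stability measure for $G$ induces one for each Levi subgroup $L$, by giving a chamber $C'\subset U_M\cap V_L$ the mass $\mu_M(C'+U_L)$.

For a chamber $C\subset U_M$ and a point $a\in V$, put
\begin{equation}\label{eq:u}
u(C,a)=\sum_{F\le C}(-1)^{\dim C-\dim F}\,\one[a\in F^\circ]\,\mu_M(C+\spn F),
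\end{equation}
where $F$ runs over the faces of $C$. Define numbers $c(F)$ recursively by $c(\{0\})=1$ and
\begin{equation}\label{eq:c}
\sum_{F\le C}(-1)^{\dim F}c(F)\,\mu_M(C+\spn F)=0
\qquad\text{for every chamber $C\subset U_M\ne0$}.
\end{equation}
\end{definition}

Take $n=1$, and let $q\colon\cP\to\M$ be the flag bundle, with relative tangent bundle $\bT_q$. Let $\cD$ be the set of chambers into which the root hyperplanes and the hyperplanes $V_L$, for $L$ maximal, cut $V$. By a \emph{small} point we mean a rational point, sufficiently near $0$, in the interior of some $D\in\cD$. For small dominant $a$, the stack $\cP(a)$ maps to $\Mss$ and depends only on $D$.

Call a Levi subgroup $M$ \emph{relevant} if $\delta$ has a lift to $\pi_1(M)$ whose elements lie in $V_M$. Such a lift is unique, and we write $\Mss_M$ for the semistable stack of that degree.

\begin{theorem}\label{thm:inv}
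There is a unique way to assign to every $(G,\delta,\mu)$ an $A^*(S)$-linear map
\[
\int_{\inv{\Mss}}\colon A^*(\Mss)\longrightarrow A^{*-\dim(\M/S)}(S)
\]
such that, for every small dominant $a$ and every $\gamma\in A^*(\Mss)$,
\begin{equation}\label{eq:joyce}
\int_{\cP(a)}\gamma\,e(\bT_q)
=\sum_{M\text{ relevant}}|W_M|\sum_{C\subset U_M}u(C,a)\,J_{\xi,C}\int_{\inv{\Mss_M}}\frac{\gamma}{e(N_M)}.
\end{equation}
Here each $M$ carries the induced stability measure, and each inner sum is independent of $\xi$. Moreover, there is a $W$-invariant function $\lambda\colon\cD\to\Q$ with total sum $1$ such that
\begin{equation}\label{eq:avg}
\int_{\inv{\Mss}}\gamma=\sum_{D\subset C_0}\lambda(D)\int_{\cP(a_D)}\gamma\,e(\bT_q),
\end{equation}
where $a_D$ is a small point of $D$.
\end{theorem}

The term $M=G$ of \eqref{eq:joyce} is $|W|\int_{\inv{\Mss}}\gamma$. So \eqref{eq:joyce} is a recursive definition, and the content of the theorem is that the result does not depend on $a$. For vector bundles, relations of this shape, written with Joyce's Lie bracket, are proved in \cite{Mo,BK}. If no $M\ne G$ is relevant, then $\Mss$ is a proper Deligne--Mumford stack, $\cP(a)$ is a flag bundle over it, and $\inv{\Mss}$ is its fundamental class.

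\subsection{The main results}

For $d\in\delta\cap C_0^\circ$, put $c(d)=c(C_0\cap d^\perp)$. For a generic $\xi\in V^*$, put
\[
\Res=\frac1{|W|}\sum_{w\in W}J_{w\xi,C_0}.
\]

\begin{theorem}\label{thm:main}
Let $G$, $\delta$, $\mu$ and $X\to S$ be arbitrary. For every admissible $\Theta$ and every $\gamma\in A^*(\M)$,
\begin{equation}\label{eq:main}
\int_{\inv{\Mss}}e^\Theta\gamma
=\Res\sumbar_{d\in\delta\cap C_0^\circ}c(d)\int_{\Pic_T^d}\frac{\iota_d^*(e^\Theta\gamma)}{e(N_d)}
\qquad\text{in }A^*(S).
\end{equation}
\end{theorem}

Part of the assertion is that the regularized sum is defined; see Lemma~\ref{lem:poly}. If we replace $\Theta$ by $k\Theta$, then \eqref{eq:main} is a polynomial in $k$ with constant term $\int_{\inv{\Mss}}\gamma$. By excision, every Chow class on $\Mss$ comes from $\M$. So the formula determines the invariant completely.

We deduce Theorem~\ref{thm:main} from the following formula for parabolic bundles.

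\begin{theorem}\label{thm:par}
Let $n\ge1$ and let $a$ be a generic weight. For every admissible $\Theta$, every $\gamma\in A^*(\cP)$ and every generic $\xi$,
\begin{equation}\label{eq:par}
\int_{\cP(a)}e^\Theta\gamma
=\sum_{C\subset V}J_{\xi,C}\sum_{v\in W^{n-1}}\ \sumbar_{d\in\delta:\ p(d,v;a)\in C^\circ}\ 
\int_{\Pic_T^d}\frac{\iota_{d,v}^*(e^\Theta\gamma)}{e(N_{d,v})},
\end{equation}
where $C$ runs over the Weyl chambers.
\end{theorem}

The proofs of Theorems~\ref{thm:inv}--\ref{thm:par} are in Appendix~\ref{app:proof}. In outline, the two sides of \eqref{eq:par} have the same jumps across walls, by induction on the rank. Near a facet of the alcove, both are anti-invariant under the corresponding reflection. Their difference is therefore anti-invariant under all simple affine reflections, and this forces it to vanish. Averaging \eqref{eq:par} as in \eqref{eq:avg} then gives \eqref{eq:main}.

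\subsection{Comparison with previous results}

\begin{proposition}\label{prop:GL}
Let $\mu$ be uniform, and let $m$ be the number of $i$ with $\omega_i(d)=0$.
\begin{enumerate}
\item[(i)] For $G=\mathrm{GL}_r$, we have $c(d)=1/(m+1)$. In coordinates $(z_0,\dots,z_{r-1})$ with $z_0=0$, one can take
\[
\Res=\frac{(-1)^{r-1}}r\res_{z_{r-1}}\circ\dots\circ\res_{z_1}.
\]
If $S$ is a point, the homology class defined by $\inv{\Mss}$ on the rigidified stack of complexes is Joyce's invariant.
\item[(ii)] For $G=\mathrm{Sp}_{2\ell}$ or $\mathrm{SO}_{2\ell+1}$, we have $c(d)=4^{-m}\binom{2m}m$.
\end{enumerate}
\end{proposition}

\begin{proof}
In type A, a chamber $C$ of an $m$-dimensional $U_M$ is an ordering of $m+1$ blocks. A $j$-dimensional face $F$ gathers them into consecutive groups of sizes $n_0,\dots,n_j\ge1$, and $\mu_M(C+\spn F)=\prod1/n_i!$. With $c(F)=1/(j+1)$, the left side of \eqref{eq:c} is the coefficient of $y^{m+1}$ in $\log(1+(e^y-1))$, which is zero.

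In types B and C, the chambers are signed orderings of $m$ blocks. A $j$-dimensional face sets $n_0\ge0$ blocks to zero and gathers the rest into $j$ groups, and the mass is $2^{-n_0}\prod1/n_i!$. With $(-1)^jc(F)=\binom{-1/2}j$, the left side of \eqref{eq:c} is the coefficient of $y^m$ in $e^{y/2}(1+(e^y-1))^{-1/2}=1$. This proves both formulae for $c(d)$.

For $\mathrm{GL}_r$, take $\xi=\sum_i(z_0-z_i)$. The other points of its orbit lie outside the cone of positive roots, so $\Res=\frac1rJ_{\xi,C_0}$. A basis $\fB$ of positive roots $z_i-z_j$, $i<j$, is a tree on $\{0,\dots,r-1\}$. Its cone contains $\xi$ exactly when every vertex $j\ge1$ is joined to a smaller vertex. The iterated residue of $1/\prod_{\beta\in\fB}\beta$ is $(-1)^{r-1}$ for these trees and $0$ for the others. This gives the formula for $\Res$.

Finally, let $S$ be a point and work in cohomology. The exponential in \eqref{eq:euler} is then $1$. Writing $|d|=\sum d_i$, formula \eqref{eq:main} becomes
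\[
\res_{z_{r-1}}\cdots\res_{z_1}
\frac{(-1)^{(g-1)r(r-1)/2+(r-1)(|d|-1)}}{r\prod_{i<j}(z_i-z_j)^{2g-2}}
\sumbar_{d_0+\dots+d_{i-1}\le i|d|/r}\frac1{m+1}\int_{\Pic_T^d}\iota_d^*(e^\Theta\gamma).
\]
This is Bu's expression for Joyce's class \cite[Theorem~5.7(i)]{Bu}, paired with $e^\Theta\gamma$. Indeed, his product $\prod_i\exp(\tilde z_iD_{(1,d_i)})\sigma(-s_{1,2,2})$ is the functional $\int_{\Pic_T^d}\iota_d^*$, written in variables $s$ dual to the tautological classes. For $\Theta$ equal to $k$ times the determinant class, pairing with $e^\Theta\gamma$ means applying a differential operator in $s$, then setting $s_{1,2,2}=-2rk$ and the other variables to zero. These operations take his regularized geometric series to \eqref{eq:sumbar}.
\end{proof}

\subsection{The Verlinde formula}

\begin{theorem}\label{thm:RR}
Let $G=\mathrm{GL}_r$ and $g\ge2$, with any degree and any $\mu$. Let $\mathcal V$ be a vector bundle on the good moduli space $f\colon\mathsf M\to S$ of $\Mss$. Then
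\[
\ch(Rf_*\mathcal V)=\int_{\inv{\Mss}}\ch(\mathcal V)\,\td(\bT_{\M/S}).
\]
\end{theorem}

For a power of a theta line bundle, the left side is the Chern character of the Verlinde bundle, and Theorem~\ref{thm:main} computes the right side. For a single curve, Riemann--Roch formulae for Joyce's classes are also studied in \cite{KM}.

\begin{proof}
For small $a$, the stack $\cP(a)$ is a smooth projective $S$-scheme. By Grothendieck--Riemann--Roch, the integral of $\ch(\mathcal V)\td(\bT_{\M/S})e(\bT_q)$ over it is the Chern character of the direct image of $\sum_j(-1)^j\mathcal V\otimes\wedge^j\bT_q^\vee$.

Now $\cP(a)$ is the GIT semistable locus, relative to $\mathsf M$, in $q^{-1}(\Mss)$. We use the quantization theorem \cite{Te}, \cite[Theorem~3.29]{HL}. It says that removing the unstable strata does not change the cohomology of a vector bundle if, on the centre of each stratum, its weights are smaller than the weight of the determinant of the conormal bundle.

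Consider a stratum with cocharacter $\eta$, and let $w$ be the sum of the positive weights of $\bT_q^\vee$ on its centre. The weights of $\mathcal V\otimes\wedge^j\bT_q^\vee$ are at most $w$. The determinant of the conormal bundle has weight
\[
w+\sum_{\alpha(\eta)>0}\alpha(\eta)\bigl(g-1+\alpha(d)\bigr)=w+(g-1)\sum_{\alpha(\eta)>0}\alpha(\eta)>w.
\]
The terms in $d$ cancel because the underlying graded bundle is semistable. So the direct image may be computed on $q^{-1}(\Mss)$. There $\sum_j(-1)^jRq_*\wedge^j\bT_q^\vee=r!\,[\mathcal O]$, and we obtain $r!\,Rf_*\mathcal V$. The result follows from \eqref{eq:avg}, since $\sum_{D\subset C_0}\lambda(D)=1/r!$.
\end{proof}

\section{Results for elliptic curves}\label{sec:ell}

Let $X$ be an elliptic curve and $G$ a semisimple group with exponents $m_1,\dots,m_\ell$. Then $\M$ has dimension zero, and the invariant is a number.

\begin{theorem}
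For every $\delta$ and $\mu$, and any $d\in\delta$,
\[
\int_{\inv{\Mss}}1=(-1)^{\ell+2\rho(d)}\frac{m_1\cdots m_\ell}{|W|\,|\pi_1(G)|}.
\]
\end{theorem}

\begin{proof}
Take $\gamma=1$ and let $\Theta$ be the determinant class. Put $\kappa=\sum_{\alpha\in\Phi}\alpha\otimes\alpha$. On $\Pic_T^d\cong X\otimes\Lambda$, the class $\Theta$ gives the polarization defined by $\kappa$. So the integral in \eqref{eq:main} is $(-1)^{2\rho(d)}\det(\kappa|_\Lambda)\,e^{-\kappa(d,z)}$.

The regularized sum of $c(d)e^{-\kappa(d,z)}$ has degree $-\ell$ part $(-1)^\ell/\prod_i\kappa(\alpha_i^\vee,z)$, where the $\alpha_i$ are the simple roots. The boundary of the cone contributes only poles of lower order. The forms $\kappa(\alpha_i^\vee,\cdot)$ are positive multiples of the $\alpha_i$, and their determinant on $\Lambda$ has absolute value $|\pi_1(G)|\det(\kappa|_\Lambda)$. It remains to count the $w$ for which $w\xi$ lies in the cone spanned by the simple roots. This number is $m_1\cdots m_\ell$, by De Concini--Procesi \cite{DP} and Denham \cite{De}.
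\end{proof}

For $G_2$ the invariant is $5/12$. For $\mathrm{SL}_r$ it is $(-1)^{r-1}/r$. After allowing for the generic stabilizer $\mu_r$, this matches the value found in \cite[\S6]{Bu} by a Fourier--Mukai transform.

\appendix
\section{Regularized sums and residues}\label{app:res}

\subsection{The regularized sum}

Let $R(U_M)$ be the ring of formal power series on $U_M$, with the restricted roots inverted. For a rational polyhedron $\Pi\subset V$, the series $\sum_{d\in\delta\cap\Pi}e^{u(d)}$ determines a meromorphic function $S_\Pi(u)$ of $u\in V^*_{\mathbb C}$. This function is linear in the indicator function of $\Pi$, and it is zero if $\Pi$ contains a line \cite[Chapter~VIII]{Ba}, \cite[Appendix~A]{Bu}. If $\Pi$ is a translate of a cone spanned by independent coroots, the poles of $S_\Pi$ near $0$ lie on hyperplanes $u(\alpha^\vee)=0$.

Fix a form $b$ as in the definition of admissibility. Call a family $(f_d)_{d\in\delta}$ \emph{summable} if
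\[
f_d=e^{b(d,z)}\sum_jp_j(d)\,r_j(z),
\]
where the sum is finite, the $p_j$ are polynomials, and $r_j\in R(V)\otimes A^*(S)$. For $\Pi$ a translate of a cone as above, define
\begin{equation}\label{eq:sumbar}
\sumbar_{d\in\delta\cap\Pi}f_d=\sum_jr_j(z)\,\bigl(p_j(\partial_u)S_\Pi\bigr)\big|_{u=b(\cdot,z)}\ \in R(V)\otimes A^*(S).
\end{equation}
Sums with coefficients that are constant on the open faces of $\Pi$ are defined by linearity. The operation \eqref{eq:sumbar} is compatible with translations of $d$, with the action of $W$, and with differentiation in $z$. In particular, it commutes with shifting $z$ by a nilpotent element of $V\otimes A^*(S)$.

\subsection{The Jeffrey--Kirwan residue}

Let $U=U_M$. For a basis $\fB$ of $U^*$ consisting of restricted roots, put
\[
\sigma_\fB=\frac1{\prod_{\beta\in\fB}\beta},\qquad
\Gamma_\fB=\{\beta\ge0\text{ for all }\beta\in\fB\},
\]
and let $\det\fB$ be its determinant on the lattice of $U$. A covector $\xi$ is \emph{generic} if it lies in no hyperplane spanned by restricted roots.

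We use the following facts from Brion--Vergne \cite{BrV}. The part of $R(U)$ of degree $-\dim U$ is spanned by the $\sigma_\fB$ and by fractions whose denominators do not span $U^*$. The latter fractions are derivatives. For a chamber $C$ and a generic $\xi$, there is a unique functional $J_{\xi,C}$ on $R(U)$ that depends only on the part of degree $-\dim U$, kills derivatives, and satisfies
\[
J_{\xi,C}(\sigma_\fB)=\frac{\one[\xi\in\operatorname{cone}(\fB)]}{|\det\fB|}
\qquad\text{whenever $\fB$ is positive on $C$}.
\]
Since it kills derivatives, it is invariant under nilpotent shifts of the variable. For $U=0$ it is the identity.

The next two lemmas are forms of known properties of these residues; compare \cite{BrV,Sz,BoV}.

\begin{lemma}\label{lem:xi}
Let $\varphi$ be a function from the chambers of $U$ to a vector space, extended additively to unions of chambers. Suppose that $\varphi(\Gamma_\fB)$ changes sign whenever one element of $\fB$ is negated. Then $\sum_CJ_{\xi,C}\otimes\varphi(C)$ is independent of $\xi$.
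\end{lemma}

\begin{proof}
We claim that its value on $\sigma_\fB$ is $\varphi(\Gamma_\fB)/|\det\fB|$. Both sides change sign when an element of $\fB$ is negated, so we may assume that $\xi\in\operatorname{cone}(\fB)$. Then $J_{\xi,C}(\sigma_\fB)$ is $1/|\det\fB|$ for $C\subset\Gamma_\fB$, and zero for the other chambers.
\end{proof}

Let $L\supset M$ be maximal, with $\eta$ and $t$ as in \S2.3. Write points of $U$ as $z'+t\eta$, with $z'$ in $U'=U\cap V_L$. We give $U'$ the quotient lattice $X_*(Z_M/Z_L)$. Each chamber $C'$ of $U'$ is the projection of a unique chamber $C^+$ with edge $\eta$, and of a unique chamber $C^-$ with edge $-\eta$. In the expression $\res_tJ_{\xi',C'}$, the inverses of roots with $\beta(\eta)\ne0$ are expanded in powers of $z'/t$.

\begin{lemma}\label{lem:jump}
Let $\xi'\in\eta^\perp$ be generic for $U'$, and let $\xi$ be generic and close to $\xi'$, with $\xi(\eta)>0$. Then $J_{\xi,C^-}=0$ and $J_{\xi,C^+}=\res_tJ_{\xi',C'}$.
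\end{lemma}

\begin{proof}
Roots that are positive on $C^-$ satisfy $\beta(\eta)\le0$, which gives the first claim. For the second, both sides kill derivatives and parts of the wrong degree. So it suffices to evaluate them on $\sigma_\fB$, with $\fB$ positive on $C^+$. Put $\fB'=\fB\cap\eta^\perp$.

If $\fB'$ does not span $\eta^\perp$, then $\xi'\notin\operatorname{cone}(\fB)$, and both sides vanish. Otherwise $\fB=\fB'\cup\{\beta\}$ and $|\det\fB|=\beta(\eta)\,|\det\fB'|$. Moreover, $\xi\in\operatorname{cone}(\fB)$ if and only if $\xi'\in\operatorname{cone}(\fB')$. So the two values agree.
\end{proof}

\subsection{The coefficient function}

A function $\nu$ on polyhedral cones is a \emph{valuation} if it extends linearly to the span of their indicator functions. We need two standard facts \cite[Chapter~1]{Sc}, \cite[Chapter~IV]{Ba}. First, $\nu$ is a valuation as soon as
\[
\nu(\Gamma)=\nu(\Gamma_+)+\nu(\Gamma_-)-\nu(\Gamma_0)
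\]
whenever a hyperplane cuts $\Gamma$ into two cones $\Gamma_\pm$ of the same dimension, meeting in $\Gamma_0$. Second, polarity extends linearly to the span of indicator functions. It exchanges cones of dimension less than $\ell$ with cones that contain a line.

The following argument is modelled on the classical duality between internal and external angles.

\begin{lemma}\label{lem:lambda}
(i) For $a$ in the interior of some $D\in\cD$, the function $u(\cdot,a)$ satisfies the hypothesis of Lemma~\ref{lem:xi}.

(ii) There is a $W$-invariant $\lambda\colon\cD\to\Q$ such that $\sum_{D\subset F^\circ}\lambda(D)=c(F)$ for every face $F$ of a Weyl chamber.
\end{lemma}

\begin{proof}
On every subspace $U\subset V$, choose a probability measure $\mu_U$ that vanishes on proper subspaces, and that gives the chambers their prescribed masses when $U=U_M$. For a real function $\nu$ on cones, put
\[
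\tilde\nu(\Gamma)=\sum_{F\le\Gamma}(-1)^{\dim\Gamma-\dim F}\nu(F)\,\mu_{\spn\Gamma}(\Gamma+\spn F).
\]
Suppose that a hyperplane cuts $\Gamma$. The faces of $\Gamma_\pm$ are the uncut faces of $\Gamma$ on that side, together with $F_\pm$ and $F_0$ for the cut faces $F$. At a face lying in the hyperplane, the tangent cone of $\Gamma$ is the union of those of $\Gamma_+$ and $\Gamma_-$. At other faces the tangent cone is unchanged. Hence
\begin{multline}\label{eq:cut}
\tilde\nu(\Gamma_+)+\tilde\nu(\Gamma_-)-\tilde\nu(\Gamma)\\
=\sum_{F\text{ cut}}(-1)^{\dim\Gamma-\dim F}\mu_{\spn\Gamma}(\Gamma+\spn F)
\bigl(\nu(F_+)+\nu(F_-)-\nu(F_0)-\nu(F)\bigr).
\end{multline}

For (i), take the valuation $\nu(F)=\one[a\in F^\circ]$. By \eqref{eq:cut}, $\tilde\nu$ is the additive extension of $u(\cdot,a)$ to convex unions of chambers. If $\fB'$ is obtained from $\fB$ by negating one element, then every face of $\Gamma_\fB\cup\Gamma_{\fB'}$ contains a line $U_L$. As $a\notin V_L$, the function $\tilde\nu$ vanishes on this union.

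For (ii), define $\nu$ recursively by $\nu(\{0\})=1$ and $\tilde\nu(\Gamma)=0$ for $\Gamma\ne\{0\}$. It agrees with $c$ on the faces of Weyl chambers. By induction on dimension, \eqref{eq:cut} shows that $\nu$ is a valuation, and the recursion shows that it vanishes on cones containing a line. So $\Gamma\mapsto\nu(\Gamma^\circ)$ is a valuation that vanishes on cones of dimension less than $\ell$.

Each $F^\circ$ is a union of members of $\cD$, so $\lambda(D)=\nu(D^\circ)$ solves the required equations. These equations are linear, rational and $W$-invariant. They therefore have a rational $W$-invariant solution.
\end{proof}

\section{Proof of Theorems~\ref{thm:inv}--\ref{thm:par}}\label{app:proof}

\subsection{Reflections on the Chow ring}

A character $\chi$ of $T/Z$ defines a line bundle on $\cP$ through the flag at $x$. Its first Chern class $z_\chi$ satisfies $\iota_{d,v}^*z_\chi=\chi(z)$. The \emph{simple affine roots} are the simple roots and the functions $1-\theta$, where $\theta$ is the highest root of a simple factor. Put $z_{1-\theta}=\psi-z_\theta$. For a simple affine root $\alpha$, let $s_\alpha$ be the reflection of $V$ in the facet $\alpha=0$ of the alcove, and $\bar s_\alpha$ its linear part.

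The flag at $x$ is an Iwahori level structure. Enlarging the Iwahori group to the minimal parahoric group of $\alpha$ gives a $\mathbb P^1$-bundle
\[
q_\alpha\colon\cP\longrightarrow\cP_\alpha,\qquad c_1(\bT_{q_\alpha})=-z_\alpha.
\]
The parahoric group schemes are equivariant under loop rotation, so they exist in families, by pull-back along the map $X\to[\mathbb A^1/\Gm]$ defined by $x$. For $\alpha=1-\theta$, the additional root space is $\mathfrak g_\theta\otimes\mathcal O(x)|_x$, which explains the term $\psi$.

The ring $A^*(\cP)$ is free over $A^*(\cP_\alpha)$ on $1$ and $z_\alpha$, and $z_\alpha^2\in A^*(\cP_\alpha)$. So there is a ring involution $s_\alpha$ that fixes $A^*(\cP_\alpha)$ and negates $z_\alpha$, namely
\begin{equation}\label{eq:s}
s_\alpha\gamma=\gamma+z_\alpha\,q_\alpha^*q_{\alpha*}\gamma.
\end{equation}
It sends $z_\chi$ to $z_{\bar s_\alpha\chi}$ plus a multiple of $\psi$. The involutions for the simple roots generate the usual action of $W$ on the Chow ring of a flag bundle.

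Define an involution $\sigma_\alpha$ of $\coprod_{d,v}\widetilde\M_T^d$ by
\[
\sigma_\alpha(E,v)=(s_\alpha E,s_\alpha v)\ \text{ for a simple root $\alpha$},\qquad
\sigma_{1-\theta}(E,v)=\bigl(s_\theta(E(\theta^\vee x)),s_\theta v\bigr).
\]
Let $\iota=\coprod\iota_{d,v}$, with normal complex $N$. The reflection $s_\alpha$ is represented in the parahoric group of $\alpha$, so $q_\alpha\iota\sigma_\alpha\cong q_\alpha\iota$. Since $x^*\mathcal O(x)$ has class $-\psi$, we also find $\sigma_\alpha^*\iota^*z_\alpha=-\iota^*z_\alpha$. Now $N$ is the sum of $\iota^*\bT_{q_\alpha}$ and the moving part of the tangent complex of $\cP_\alpha$. This gives the first two of the identities
\begin{equation}\label{eq:sym}
\iota^*s_\alpha=\sigma_\alpha^*\iota^*,\qquad
\sigma_\alpha^*e(N)=-e(N),\qquad
p(\sigma_\alpha(d,v);s_\alpha a)=\bar s_\alpha\,p(d,v;a).
\end{equation}
In the third, $s_\alpha$ acts on $a_1$ only, and the identity follows from $s_{1-\theta}(a_1)=s_\theta a_1+\theta^\vee$.

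For a highest root $\theta$, put $\tau=s_{1-\theta}s_\theta$. Under $\iota^*$, this operator corresponds to the twist $(E,v)\mapsto(E(\theta^\vee x),v)$. As $s_\theta$ is conjugate to a simple reflection, \eqref{eq:s} gives
\begin{equation}\label{eq:tau}
\begin{gathered}
\gamma-s_\theta\gamma\in z_\theta A^{j-1}(\cP),\qquad
\tau\gamma-\gamma\in(z_\theta,\psi)A^{j-1}(\cP)\qquad\text{for }\gamma\in A^j(\cP),\\
\tau z_\chi-z_\chi\in\Q\psi.
\end{gathered}
\end{equation}

Fix an admissible $\Theta$. It is $W$-invariant, and \eqref{eq:s} shows that $\tau\Theta-\Theta$ is a multiple of $\psi-z_\theta$. The part of $\iota^*(\tau\Theta-\Theta)$ that is linear in $z$ is $b(\theta^\vee,z)\ne0$. Therefore
\begin{equation}\label{eq:level}
\tau\Theta=\Theta+k(z_\theta-\psi),\qquad k\ne0.
\end{equation}

Let $\cE\subset\prod_jA^j(\cP)$ be the span of the classes $e^\Theta h\gamma$, where $h$ is a formal power series in the $z_\chi$ and $\gamma\in A^*(\cP)$. Since $\psi$ is nilpotent, $\cE$ is stable under all $s_\alpha$. For $m\in\cE$, put
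\[
f_{d,v}(m)=\int_{\Pic_T^d}\frac{\iota_{d,v}^*m}{e(N_{d,v})}.
\]

\begin{lemma}\label{lem:poly}
For every $m\in\cE$ and every $v$, the family $(f_{d,v}(m))_{d\in\delta}$ is summable.
\end{lemma}

\begin{proof}
Identify the stacks $\widetilde\M_T^d$, for $d\in\delta$, by twisting at $x$. We first show that $\iota_{d,v}^*\gamma$ is polynomial in $d$ for every $\gamma\in A^j(\cP)$.

Filter $A^*(\cP)$ by the powers of the ideal generated by the $z_\chi$ and $\psi$, counting each $z_\chi$ with weight $1$ and $\psi$ with weight $2$. This filtration is $W$-invariant, and by \eqref{eq:tau}, $\tau-1$ raises it strictly. So any product of $2j+1$ operators of the form $w\tau w^{-1}-1$ kills $A^j(\cP)$. Under $\iota^*$, these operators become the finite differences along the $W$-conjugates of the coroots $\theta^\vee$. Such conjugates generate the coroot lattice, so $\iota_{d,v}^*\gamma$ is a polynomial in $d$ of degree at most $2j$.

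Twisting shifts $z$ by a multiple of $\psi$ that is linear in $d$. Hence $\iota_{d,v}^*\gamma$ is also polynomial in $d$ as an element of $A^*(\Pic_T^d)[z]$. Applying this to $\Theta$, we see that $\iota_d^*e^\Theta$ is $e^{b(d,z)}$ times a polynomial, because $\Pic_T^d$ has finite dimension.

Finally, $y_\alpha$ is affine-linear in $d$, and the sign in \eqref{eq:euler} is constant on $\delta$. So $1/e(N_{d,v})$ is polynomial in $d$ as well.
\end{proof}

\subsection{A vanishing lemma}

For vector bundles and tautological classes, the next lemma has a counterpart in \cite{Mo}.

\begin{lemma}\label{lem:van}
Suppose that $\ell>0$. Let $\varphi\colon\cE\to A^*(S)$ be $A^*(S)$-linear, with $\varphi\circ s_\alpha=-\varphi$ for every simple affine root $\alpha$. Then $\varphi=0$.
\end{lemma}

\begin{proof}
Since $\psi$ is nilpotent, it suffices to show that if $\varphi$ takes values in $\psi^iA^*(S)$, then it takes values in $\psi^{i+1}A^*(S)$. Write $\equiv$ for congruence modulo the latter ideal, so that $\varphi(\psi\cE)\equiv0$. Fix a highest root $\theta$. Then $\varphi\circ s_\theta=-\varphi$ and $\varphi\circ\tau=\varphi$.

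We claim that $\varphi(e^\Theta z_\theta h\gamma)\equiv0$ for all power series $h$ and all $\gamma\in A^j(\cP)$. We use induction on $j$, the case $j<0$ being trivial. By \eqref{eq:tau}, modulo $\psi$ we have $\tau h=h$ and $\tau\gamma=\gamma+z_\theta\gamma'$, with $\gamma'\in A^{j-1}(\cP)$. So \eqref{eq:level} gives
\[
0=\varphi\bigl((\tau-1)(e^\Theta h\gamma)\bigr)
\equiv\varphi\bigl(e^\Theta(e^{kz_\theta}-1)h\gamma\bigr)+\varphi\bigl(e^\Theta z_\theta e^{kz_\theta}h\gamma'\bigr).
\]
The last term is $\equiv0$ by induction. As $k\ne0$, the series $(e^{kz_\theta}-1)/z_\theta$ is invertible, and the claim follows.

Thus $\varphi(z_\theta\cE)\equiv0$. For any $m\in\cE$ we have $m-s_\theta m\in z_\theta\cE$, and hence $2\varphi(m)=\varphi(m-s_\theta m)\equiv0$.
\end{proof}

\subsection{The formula for parabolic bundles}

\begin{proof}[Proof of Theorem~\ref{thm:par}]
For $m\in\cE$, put
\[
I_a(m)=\int_{\cP(a)}m,\qquad
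I'_a(m)=\sum_CJ_{\xi,C}\sum_v\ \sumbar_{p(d,v;a)\in C^\circ}f_{d,v}(m).
\]
The second expression makes sense for generic $a_1$ anywhere in $V$. Both are $A^*(S)$-linear in $m$ and locally constant in generic $a$. For $m=e^\Theta h\gamma$ with $\gamma$ fixed, both depend on only finitely many terms of $h$. So the theorem is equivalent to $I_a=I_a'$ on $\cE$. We use induction on $\ell$, the case $\ell=0$ being a tautology.

\emph{Step 1: $I'_a$ is independent of $\xi$.}
We check the hypothesis of Lemma~\ref{lem:xi} for $\varphi(C)=\sum_v\sumbar_{p\in C^\circ}f_{d,v}(m)$. Modulo cones of lower dimension, the indicator function of $\Gamma_\fB$ is the sum of those of its chambers. Taking polars, we see that $\varphi(\Gamma_\fB)$ is the regularized sum over $p\in\Gamma_\fB^\circ$, since cones containing a line contribute zero.

Now let $\fB'$ be obtained by negating one element of $\fB$. Then $\Gamma_\fB^\circ\cup\Gamma_{\fB'}^\circ$ is a cone containing a line. The intersection $\Gamma_\fB^\circ\cap\Gamma_{\fB'}^\circ$ lies in some $V_L$, so it contains no $p(d,v;a)$. Hence $\varphi(\Gamma_\fB)+\varphi(\Gamma_{\fB'})=0$.

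\emph{Step 2: reduction to $n\ge2$.}
If $n=1$, change the base to $S'=X\setminus x(S)$, over which the diagonal is a section $x_2$ disjoint from $x$. The map $A^*(S)\to A^*(S')$ is injective. Indeed, a class $\zeta$ in its kernel satisfies $\pi^*\zeta=x_*\zeta'$ for some $\zeta'$. Applying $\pi_*$ gives $\zeta'=0$, and so $\zeta=0$.

For $a_2$ near $0$, the stack $\cP(a_1,a_2)$ is the flag bundle at $x_2$ over $\cP(a_1)$. Multiply $m$ by the Euler class of its relative tangent bundle. This class cancels the new factors of $e(N_{d,v})$, so both $I_{(a_1,a_2)}$ and $I'_{(a_1,a_2)}$ give $|W|$ times their counterparts for $a_1$.

We may therefore assume that $n\ge2$. Perturbing $a_2$, we may also assume that no wall for $a_1$ contains a facet of the alcove. From now on only $a_1$ varies.

\emph{Step 3: $I_a-I'_a$ is independent of $a_1$.}
Consider a wall as in \S2.3. The condition $p\in C^\circ$ can change across it only if $C=C^\pm$ for a Weyl chamber $C'$ of $L$. In that case
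\[
\one[p(d,v;a^+)\in(C^\pm)^\circ]-\one[p(d,v;a^-)\in(C^\pm)^\circ]=\pm\one[p(d,v;a^0)\in C'^\circ],
\]
where $C'^\circ$ is the polar inside $V_L$. By Step~1 we may choose $\xi$ as in Lemma~\ref{lem:jump}. This gives
\begin{equation}\label{eq:jumpI}
I'_{a^+}(m)-I'_{a^-}(m)=\res_t\sum_{C'}J_{\xi',C'}\sum_v\ \sumbar_{p(d,v;a^0)\in C'^\circ}f_{d,v}(m).
\end{equation}

Group the terms according to the class $\delta'\in\pi_1(L)$ of $d$ and the cosets $W_Lv_j$. These groups correspond to the terms in Proposition~\ref{prop:wc}. In each group, $e(N_{d,v})$ is the product of $e(N_{L,v})$ and the corresponding Euler class for $L$. Under \eqref{eq:gerbe}, $\Theta$ restricts to $\Theta_L+k't$ for a constant $k'$, and $\Theta_L$ is admissible for $L$ with form $b|_{V_L}$.

Take $m=e^\Theta\gamma$, and expand $\gamma/e(N_{L,v})$ in powers of $t^{-1}$. By \eqref{eq:sumbar}, this expansion commutes with the regularized sum over $\delta'$. Only finitely many of its terms survive $J_{\xi',C'}$, because their order in $z'$ tends to infinity. So the group contributes $\res_te^{k't}$ times the right side of \eqref{eq:par} for $L$, applied coefficientwise to $e^{\Theta_L}\gamma/e(N_{L,v})$. By induction, this is the corresponding term in Proposition~\ref{prop:wc}.

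Hence $I_a$ and $I_a'$ have the same jumps, and $\varphi=I_a-I'_a$ does not depend on the generic point $a_1$ of the alcove.

\emph{Step 4: anti-invariance.}
Let $\alpha$ be a simple affine root. Choose a generic weight $a^0$ with $a_1^0$ in the interior of the facet $\alpha=0$, and let $a$ be a nearby weight in the open alcove.

Semistability for $a$ can be tested with $a^0$, and it is then constant on the fibres of $q_\alpha$. To see this, note that the points of a fibre agree away from $x$, so they have the same parabolic reductions. By the Iwasawa decomposition, the position of a reduction relative to the level structure at $x$ is an element $w$ of the extended affine Weyl group. The point $x$ contributes $(\eta,w(a_1^0))$ to the parabolic degree. Moving in the fibre replaces $w$ by $w$ or $ws_\alpha$, and $s_\alpha a_1^0=a_1^0$.

So $\cP(a)$ is a $\mathbb P^1$-bundle over an open substack of $\cP_\alpha$, which is again Deligne--Mumford and proper over $S$. Thus $I_a$ kills all classes pulled back from $\cP_\alpha$. As $m+s_\alpha m$ is such a class, $I_a\circ s_\alpha=-I_a$.

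On the other side, \eqref{eq:sym} gives
\[
f_{d,v}(s_\alpha m)(z)=-f_{\sigma_\alpha(d,v)}(m)(\bar s_\alpha z+\psi z_*),
\]
for a constant vector $z_*\in V$. The nilpotent shift commutes with $\sumbar$ and does not affect $J_{\xi,C}$. We also have $J_{\xi,C}(f\circ\bar s_\alpha)=J_{\bar s_\alpha\xi,\bar s_\alpha C}(f)$. Together with the last identity of \eqref{eq:sym} and Step~1, this shows that
\[
I'_{a^0}\circ s_\alpha=-I'_{s_\alpha a^0}=-I'_{a^0}.
\]
Since $I'_a=I'_{a^0}$, we conclude that $\varphi\circ s_\alpha=-\varphi$. By Step~3, the same $\varphi$ satisfies this for every $\alpha$. Lemma~\ref{lem:van} now gives $\varphi=0$.
\end{proof}

\subsection{The invariants as regularized sums}

Take $n=1$, and let $\lambda$ be as in Lemma~\ref{lem:lambda}. Its total sum is $c(\{0\})=1$. For small dominant $a$, put
\[
H(a)=\int_{\cP(a)}\gamma\,e(\bT_q),
\]
and extend $H$ to all small $a$ by $W$-invariance.

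\begin{proof}[Proof of Theorem~\ref{thm:inv}]
Uniqueness is clear by induction on $\ell$, and so is existence for $\ell=0$. Assume that the invariants exist for the proper Levi subgroups, and let $H'(a)$ be the sum of the terms of \eqref{eq:joyce} with $M\ne G$. By Lemmas~\ref{lem:xi} and~\ref{lem:lambda}(i), each inner sum is independent of $\xi$. As $\mu$ is $W$-invariant, it follows that $H'$ is a $W$-invariant function of small $a$.

We compare the jumps of $H$ and $H'$ across a hyperplane $V_L$, at a general point $a^0$ in the interior of $C_0$. If $L$ is not relevant, then neither is any $M\subset L$, and neither function jumps. So assume that $L$ is relevant.

In Proposition~\ref{prop:wc}, the class $e(\bT_q)$ cancels the flag directions in the normal complex. So the jump of $H$ is $\res_t$ of the left side of \eqref{eq:joyce} for $L$, with weight $a^0$ and class $\gamma/e(N_L)$.

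By \eqref{eq:u}, $u(C,\cdot)$ can jump only if $M\subset L$ and $C=C^\pm$ for a chamber $C'$ of $U_M\cap V_L$. Only the faces containing $\pm\eta$ contribute, and these correspond to the faces of $C'$. Hence
\[
u(C^\pm,a^+)-u(C^\pm,a^-)=\pm u^L(C',a^0),
\]
where $u^L$ is defined using the induced stability measure. By Lemma~\ref{lem:jump}, the jump of $H'$ is
\[
\res_t\sum_{\substack{M\subset L\\ \text{relevant}}}|W_M|\sum_{C'}u^L(C',a^0)\,J_{\xi',C'}\int_{\inv{\Mss_M}}\frac\gamma{e(N_M)}.
\]
Now $e(N_M)$ is the product of $e(N_L)$ and the Euler class for $M$ in $L$. So this is $\res_t$ of the right side of \eqref{eq:joyce} for $L$, with the same weight and class as before. By induction, the two jumps agree.

Thus $H-H'$ is constant on the small points of $C_0$, and hence on all small points. Define $|W|\int_{\inv{\Mss}}\gamma$ to be this constant, so that \eqref{eq:joyce} holds. By \eqref{eq:u}, \eqref{eq:c} and Lemma~\ref{lem:lambda}(ii), we have $\sum_D\lambda(D)u(C,a_D)=0$ for every $C\ne\{0\}$. Therefore
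\begin{equation}\label{eq:avg2}
|W|\int_{\inv{\Mss}}\gamma=\sum_{D\in\cD}\lambda(D)H(a_D),
\end{equation}
which is \eqref{eq:avg}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Define $H$ using the class $e^\Theta\gamma$, and put
\[
f_d=\int_{\Pic_T^d}\frac{\iota_d^*(e^\Theta\gamma)}{e(N_d)}.
\]
Then $f_d=f_{d,1}(e^\Theta\gamma\,e(\bT_q))$, so the family $(f_d)$ is summable. It also satisfies $f_{wd}(wz)=f_d(z)$. For small dominant $a$, Theorem~\ref{thm:par} gives
\[
H(a)=\sum_CJ_{\xi,C}\sumbar_{d+a\in C^\circ}f_d.
\]
The right side is independent of $\xi$, so it is $W$-invariant in $a$. Hence the equality holds for all small $a$.

For small $a$, we have $d+a\in C^\circ$ if and only if $d\in C^\circ$ and $a\in(C\cap d^\perp)^\circ$. By \eqref{eq:avg2} and Lemma~\ref{lem:lambda}(ii),
\[
|W|\int_{\inv{\Mss}}e^\Theta\gamma=\sum_CJ_{\xi,C}\sumbar_{d\in\delta\cap C^\circ}c(C\cap d^\perp)\,f_d.
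\]
In the term $C=w^{-1}C_0$, change the variables $d$ and $z$ by $w$. That term becomes
\[
J_{w\xi,C_0}\sumbar_{d\in\delta\cap C_0^\circ}c(d)\,f_d,
\]
and summing over $w$ gives \eqref{eq:main}.
\end{proof}

\end{document}
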